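\documentclass[oneside]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Iso}{Iso}

\title{Indivisible Banach Spaces and Distortion of Unit Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article determines which separable Banach spaces are \emph{indivisible}, meaning that every bounded uniformly continuous function on the unit sphere is almost constant on some almost isometric copy of the whole space.
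In infinite dimension, they are exactly the spaces that embed almost isometrically into $c_0$.
It follows that the unit sphere of every nonzero separable Banach space has distortion under the action of its isometry group, which answers a question of Hjorth.

The method comes from the model theory of dual linear continua.
We attach two monotone functions to each unit vector and color the vector by their type, which is the curve they trace in the square.
In an indivisible space, this curve stabilizes to an arc of the unit circle of some $\ell_p^2$, and the space embeds into an $\ell_p$-sum of finite-dimensional spaces.
A theorem of Odell and Schlumprecht then excludes every finite $p$.
\end{abstract}

\maketitle

\section{Introduction}
Infinite Ramsey theory sorts structures according to the pigeonhole principles they obey.
The most basic of these is indivisibility: however the points are colored with finitely many colors, some copy of the whole structure receives only one.
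The rational order and the random graph are indivisible.
For a metric structure, the colorings are bounded uniformly continuous functions, and one asks only for a copy on which the function has small oscillation.
In this sense the Urysohn sphere is indivisible, by a theorem of Nguyen Van Th\'e and Sauer \cite{nvts}, and so is the unit sphere of $c_0$, by a theorem of Gowers \cite{gowers}.
Odell and Schlumprecht \cite{os} showed that the unit sphere of $\ell_p$ is not, for any $1 \leq p < \infty$.

Kechris, Pestov and Todorcevic \cite{kpt} expressed such properties in terms of group actions.
There the copies are the images of the structure under pointwise limits of automorphisms, and failure of the pigeonhole principle is called \emph{distortion}.
Hjorth \cite{hjorth} proved that every nontrivial Polish group, acting on itself, has distortion.
He asked whether the unit sphere of every separable Banach space has distortion under its group of linear isometries, and the question appears in Pestov's list \cite{pestov}.
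For Hilbert space, a positive answer is equivalent to the theorem of Odell and Schlumprecht.
We know of no earlier answer in general, and of no earlier description of the indivisible separable Banach spaces.

The classical theory of distortion decides neither problem.
In a space containing no copy of $c_0$, it finds a subspace carrying a function that cannot be stabilized, but a copy of the original space need not come near that subspace.
There are also positive results close by.
Every coloring stabilizes on almost Euclidean subspaces of any finite dimension \cite{milman}, and on the Gurarij space it stabilizes on a copy of any given finite-dimensional space \cite{bllm}.
Bice, de Rancourt, Hubi\v{c}ka and Kone\v{c}n\'y \cite{bdhk} have shown that the nonseparable space $\ell_\infty$, which contains every separable space, is indivisible for weak$^*$ Borel colorings.

Our main tool is taken from the work of Anderson and Ben Yaacov \cite{ab} on distal metric structures, which builds on \cite{by}.
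They study the monotone surjections from a linear continuum onto $[0,1]$, and show that the type of a tuple of such functions is determined by its image, a connected chain in a cube.
These chains form a compact space in the Hausdorff metric.
For us, the point is that a type forgets when two monotone quantities change and remembers only how they change relative to each other.
It therefore carries information that cannot be erased by moving to a distant copy of the space.

In Section \ref{sec_osc}, we define indivisibility, and observe that by Gowers's theorem, it holds for infinite-dimensional spaces that embed almost isometrically into $c_0$.

In Section \ref{sec_types}, we assign a type to each unit vector of a separable space.
One function records how much of the norm of the vector is detected by the first $n$ functionals of a norming sequence, and the other records its distance from the $n$th space of a finite-dimensional filtration.
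We show that in an indivisible space, the type stabilizes to the positive part of the unit circle of $\ell_p^2$, for some $p$.
The passage from a stabilized function to $\ell_p$ follows a pattern going back to Milman \cite{milman}, and the functional equation we solve is that of Bohnenblust \cite{bohnenblust}.

Section \ref{sec_ind} contains the classification, Theorem \ref{thm_main}: a separable infinite-dimensional Banach space is indivisible if and only if it embeds almost isometrically into $c_0$.
We first embed an indivisible space into an $\ell_p$-sum of finite-dimensional spaces, and then apply the theorem of Odell and Schlumprecht.
Kalton and Werner \cite{kw} obtained such embeddings for separable spaces that do not contain $\ell_1$ and whose norm is $\ell_p$-additive along weakly null sequences.
Our argument uses the self-embeddings of the space instead, which lets us treat $p = 1$ along with the other exponents.

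In Section \ref{sec_iso}, we answer Hjorth's question positively (Theorem \ref{thm_hjorth}).
Finally, in Section \ref{sec_non}, we list some spaces that are not indivisible, and give an explicit coloring that oscillates on every isomorphic copy of $C[0,1]$ or of the Gurarij space.

No model theory is needed to follow the proofs.
General references for the Banach space theory are \cite{bl,lt}.

\section{Oscillation Stability}\label{sec_osc}
Banach spaces are real unless stated otherwise, subspaces are closed, and $S_E$ denotes the unit sphere of $E$.

\begin{defn}
A linear map $J : E \to X$ is an \emph{$\eps$-embedding} when
$$(1+\eps)^{-1}\norm{x} \leq \norm{Jx} \leq (1+\eps)\norm{x}$$
for all $x \in E$.
The space $E$ \emph{embeds almost isometrically} into $X$ when there is an $\eps$-embedding $E \to X$ for every $\eps > 0$.
\end{defn}

Any isomorphic embedding $J : E \to X$ induces a Lipschitz map $\hat J : S_E \to S_X$, given by $\hat J x = Jx/\norm{Jx}$.
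It sends $S_Y$ onto $S_{JY}$ for each subspace $Y \subseteq E$.

\begin{defn}
A \emph{coloring} of $E$ is a bounded uniformly continuous function $f : S_E \to \R$.
If $f$ is any map from $S_E$ to a metric space and $Y \subseteq E$ is a subspace, let $\osc(f,Y)$ be the diameter of $f(S_Y)$.

An infinite-dimensional Banach space $E$ is \emph{indivisible} when for every coloring $f$ and every $\eps > 0$, there is an $\eps$-embedding $J : E \to E$ with $\osc(f,JE) < \eps$.
\end{defn}

Every coloring is a uniform limit of Lipschitz colorings, so it would be equivalent to consider only those.
We may also allow colors in any compact metric space.

\begin{lem}\label{lem_compact}
Let $E$ be indivisible, let $K$ be a compact metric space, and let $f : S_E \to K$ be uniformly continuous.
For every $\eps > 0$, there is an $\eps$-embedding $J : E \to E$ with $\osc(f,JE) < \eps$.
\end{lem}
\begin{proof}
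Let $k_1,\dots,k_m$ be an $\frac{\eps}{4}$-net in $K$, and let $f_i(x) = d(f(x),k_i)$.
Choose $0 < \delta \leq \frac{\eps}{4}$ with $(1+\delta)^m \leq 1+\eps$.
Let $J_0$ be the identity.
Given $J_{i-1}$, apply indivisibility to the coloring $f_i \circ \hat J_{i-1}$ to find a $\delta$-embedding $V_i : E \to E$ with $\osc(f_i, J_{i-1}V_iE) < \delta$, and let $J_i = J_{i-1}V_i$.

Then $J = J_m$ is an $\eps$-embedding, and $\osc(f_i,JE) < \delta$ for all $i$, as the spaces $J_iE$ decrease.
Given $x,y \in S_{JE}$, choose $i$ with $f_i(x) \leq \frac{\eps}{4}$.
Then $f_i(y) \leq \frac{\eps}{2}$, so $d(f(x),f(y)) \leq \frac{3\eps}{4}$.
\end{proof}

The positive half of our classification rests on two known results.

\begin{fact}[{\cite{gowers}}]\label{fact_gowers}
For every coloring $f$ of $c_0$ and every $\eps > 0$, there is an infinite-dimensional subspace $W \subseteq c_0$ with $\osc(f,W) < \eps$.
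\end{fact}

\begin{fact}[{\cite{james}, \cite[Section 2.a]{lt}}]\label{fact_james}
Every infinite-dimensional subspace of $c_0$ contains an isomorphic copy of $c_0$.
If $c_0$ or $\ell_1$ embeds isomorphically into a Banach space, then it embeds into that space almost isometrically.
\end{fact}

\begin{prop}\label{prop_c0}
An infinite-dimensional Banach space that embeds almost isometrically into $c_0$ is indivisible.
\end{prop}
\begin{proof}
Let $E$ be such a space, let $f$ be a coloring of $E$, and fix $\eps > 0$.
Choose $\delta > 0$ with $(1+\delta)^3 \leq 1+\eps$, and a $\delta$-embedding $P : E \to c_0$.
By Fact \ref{fact_james}, there is a $\delta$-embedding $V : c_0 \to E$.
Fact \ref{fact_gowers}, applied to $f \circ \hat V$, gives an infinite-dimensional $W \subseteq c_0$ with $\osc(f,VW) < \eps$.
By Fact \ref{fact_james} again, there is a $\delta$-embedding $V' : c_0 \to W$.
Then $VV'P$ is an $\eps$-embedding of $E$ into $VW$.
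\end{proof}

\section{Types of Vectors}\label{sec_types}
For a linear continuum $L$ with endpoints, the dual linear continuum $M_L$ of \cite{ab} consists of the continuous nondecreasing surjections $L \to [0,1]$, with the sup metric.
In \cite[Section 4]{ab}, the type of a pair in $M_L$ is identified with its image in $[0,1]^2$, and the metric on types with the Hausdorff metric.
One of our two functions will be decreasing, so we reflect the second coordinate.

\begin{defn}
A compact set $\Gamma \subseteq [0,1]^2$ is a \emph{descending chain} when
$$(a-a')(b-b') \leq 0$$
for all $(a,b),(a',b') \in \Gamma$.
Let $\mathcal{S}$ be the set of connected descending chains containing $(0,1)$ and $(1,0)$, with the Hausdorff metric induced by the sup metric on $[0,1]^2$.
\end{defn}

Up to the reflection, $\mathcal{S}$ is the space of $2$-types of a dual linear continuum.
It is compact, because each of the defining conditions passes to Hausdorff limits.
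As in \cite{ab}, a type is parametrized by the place where it meets each line of a parallel family, and this makes types rigid.

\begin{lem}\label{lem_rigid}
If $\Gamma \in \mathcal{S}$, and $\Sigma \subseteq \Gamma$ is conn-ected and contains $(0,1)$ and $(1,0)$, then $\Sigma = \Gamma$.
\end{lem}
\begin{proof}
The map $(a,b) \mapsto a - b$ sends $\Gamma$ into $[-1,1]$.
It is injective on $\Gamma$, since $a - b = a' - b'$ implies $(a-a')^2 = (a-a')(b-b') \leq 0$.
By connectedness, it already sends $\Sigma$ onto $[-1,1]$.
\end{proof}

\subsection{Heads and Tails}
Let $E$ be a separable infinite-dimensional Banach space.
Fix finite-dimensional subspaces $\{0\} = E_0 \subseteq E_1 \subseteq \cdots$ with dense union, and functionals $\varphi_1,\varphi_2,\dots$ such that $\norm{x} = \sup_i |\varphi_i(x)|$ for all $x \in E$.

\begin{defn}
The \emph{head} and the \emph{tail} of $x \in E$ at time $n \in \N$ are
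$$R_n(x) = \max_{1 \leq i \leq n} |\varphi_i(x)|, \qquad T_n(x) = \dist(x,E_n),$$
where $R_0 = 0$.
Extend both to $t \in [0,\infty)$ by linear interpolation, and set $R_\infty(x) = \norm{x}$ and $T_\infty(x) = 0$.
The \emph{type} of $x \in S_E$ is
$$\tp(x) = \{(R_t(x),T_t(x)) : t \in [0,\infty]\}.$$
\end{defn}

Each $R_t$ and $T_t$ is a seminorm dominated by the norm.
For $n \in \N$, the kernel of $R_n$ has finite codimension, and these kernels decrease with $n$.

\begin{lem}\label{lem_lip}
The map $\tp$ sends $S_E$ into $\mathcal{S}$, and is $1$-Lipschitz.
\end{lem}
\begin{proof}
For $x \in S_E$, the function $t \mapsto R_t(x)$ increases continuously from $0$ to $1$, and $t \mapsto T_t(x)$ decreases continuously from $1$ to $0$.
In other words, $R_t(x)$ and $1 - T_t(x)$ define elements of $M_{[0,\infty]}$, so $\tp(x) \in \mathcal{S}$.
For each $t$, the points $(R_t(x),T_t(x))$ and $(R_t(y),T_t(y))$ are at distance at most $\norm{x-y}$.
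\end{proof}

Say that $x \in E$ is \emph{$\eps$-settled at $n$} when $R_n(x) \geq (1-\eps)\norm{x}$ and $T_n(x) \leq \eps\norm{x}$.
By compactness of the unit sphere, all vectors of a given finite-dimensional subspace are $\eps$-settled at all sufficiently large $n$.
To find vectors at the opposite extreme, we use a theorem of Krein, Krasnoselskii and Milman.

\begin{fact}[{\cite[Lemma 2.c.8]{lt}}]\label{fact_kkm}
If $F$ is a finite-dimensional subspace of a Banach space and $Y$ is a subspace of larger dimension, then there is $z \in S_Y$ with $\dist(z,F) = 1$.
\end{fact}

In particular, for each $n$, every infinite-dimensional subspace of $E$ contains a unit vector $z$ with $R_n(z) = 0$ and $T_n(z) = 1$.

\subsection{Constant Types}
If the type is almost constant on a subspace, then the norm of a vector in that subspace can be recovered from its head and tail at any one time.

\begin{lem}\label{lem_gauge}
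Assume $E$ is indivisible.
There is a convex, positively homogeneous function $N : [0,\infty)^2 \to [0,\infty)$, satisfying
$$\max(a,b) \leq N(a,b) \leq a + b, \qquad |N(a,b) - N(a',b')| \leq |a-a'| + |b-b'|,$$
such that for every $\eps > 0$ there is an $\eps$-embedding $J : E \to E$ with
\begin{equation}\label{eq_gauge}
\bigl|N(R_n(x),T_n(x)) - \norm{x}\bigr| \leq \eps\norm{x} \quad \text{for all } x \in JE \text{ and all } n \in \N.
\end{equation}
\end{lem}
\begin{proof}
By Lemmas \ref{lem_compact} and \ref{lem_lip} and the compactness of $\mathcal{S}$, there are a type $\Gamma \in \mathcal{S}$, positive numbers $\delta_k \to 0$, and $\delta_k$-embeddings $J_k : E \to E$, such that $d(\tp(x),\Gamma) \leq \delta_k$ for every unit vector $x \in J_kE$.

For each $k$, choose a unit vector $y_k \in J_kE$ and a time $n_k$ at which $y_k$ is $\delta_k$-settled.
By Fact \ref{fact_kkm}, there is a unit vector $z_k \in J_kE$ with $R_{n_k}(z_k) = 0$ and $T_{n_k}(z_k) = 1$.
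Then for all $a,b \geq 0$,
\begin{equation}\label{eq_test}
|R_{n_k}(ay_k + bz_k) - a| \leq \delta_k a, \qquad |T_{n_k}(ay_k + bz_k) - b| \leq \delta_k a.
\end{equation}
Let $N_k(a,b) = \norm{ay_k + bz_k}$.
These functions are convex and positively homogeneous, and they satisfy the stated Lipschitz condition.
By \eqref{eq_test}, we also have
$$\max(a,b) - \delta_k a \leq N_k(a,b) \leq a + b.$$
After passing to a subsequence, they converge pointwise to a function $N$ with all the properties listed before \eqref{eq_gauge}.

Now fix $(a,b) \neq (0,0)$.
For large $k$, the vector $ay_k + bz_k$ is nonzero, and the type of its normalization contains the point
$$\frac{\bigl(R_{n_k}(ay_k + bz_k),\,T_{n_k}(ay_k + bz_k)\bigr)}{N_k(a,b)}.$$
This point is within $\delta_k$ of $\Gamma$, and by \eqref{eq_test} it converges to $(a,b)/N(a,b)$.
Thus $\Sigma = \{(a,b) : N(a,b) = 1\}$ is contained in $\Gamma$.
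The set $\Sigma$ contains $(0,1)$ and $(1,0)$, and it is connected, being the image of the segment between these points under $v \mapsto v/N(v)$.
By Lemma \ref{lem_rigid}, $\Sigma = \Gamma$.

Finally, if $x \in J_kE$ is a unit vector and $n \in \N$, then $(R_n(x),T_n(x))$ is within $\delta_k$ of $\Gamma$, on which $N = 1$.
Hence $|N(R_n(x),T_n(x)) - 1| \leq 2\delta_k$, and $J = J_k$ satisfies \eqref{eq_gauge} once $2\delta_k \leq \eps$.
\end{proof}

The same $N$ serves at every time, so a vector made of three consecutive pieces can be measured in two ways.

\begin{lem}\label{lem_assoc}
The function $N$ is associative: $N(N(a,b),c) = N(a,N(b,c))$ for all $a,b,c \geq 0$.
\end{lem}
\begin{proof}
Fix $\eps > 0$, and let $Y = JE$ satisfy \eqref{eq_gauge}.
We claim that if $u \in Y$ is $\eps$-settled at $n$ and $v \in Y \cap \ker R_n$, then
\begin{equation}\label{eq_sum}
\bigl|\norm{u+v} - N(\norm{u},\norm{v})\bigr| \leq 3\eps(\norm{u} + \norm{v}).
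\end{equation}
As $N(0,b) = b$, applying \eqref{eq_gauge} to $v$ gives $|T_n(v) - \norm{v}| \leq \eps\norm{v}$.
Therefore
$$\bigl|R_n(u+v) - \norm{u}\bigr| \leq \eps\norm{u}, \qquad \bigl|T_n(u+v) - \norm{v}\bigr| \leq \eps\norm{u} + \eps\norm{v}.$$
The claim follows from \eqref{eq_gauge} for $u + v$ and the Lipschitz condition on $N$.

Choose $y \in S_Y$, a time $m$ at which $y$ is $\eps$-settled, and $z \in S_Y \cap \ker R_m$.
Then choose a time $n \geq m$ at which all vectors in the span of $y$ and $z$ are $\eps$-settled, and $w \in S_Y \cap \ker R_n$.
By homogeneity, we may assume that $a,b,c \leq 1$.
Let $x = ay + bz + cw$.

Applying \eqref{eq_sum} to the pair $(ay + bz, cw)$ at time $n$, and to $(ay,bz)$ at time $m$, shows that $\norm{x}$ is within $15\eps$ of $N(N(a,b),c)$.
We also have $bz + cw \in \ker R_m$.
Applying \eqref{eq_sum} to $(ay, bz + cw)$ at time $m$, and to $(bz,cw)$ at time $n$, shows that $\norm{x}$ is within $15\eps$ of $N(a,N(b,c))$.
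As $\eps$ was arbitrary, the two values agree.
\end{proof}

This identifies the limiting type.
The argument is Bohnenblust's \cite{bohnenblust}, and we include it to make clear that symmetry of $N$ is not needed.

\begin{prop}\label{prop_lp}
There is $1 \leq p \leq \infty$ such that $N(a,b) = \norm{(a,b)}_p$ for all $a,b \geq 0$.
\end{prop}
\begin{proof}
For fixed $a$, the convex function $b \mapsto N(a,b)$ attains its minimum at $b = 0$, so it is nondecreasing.
The same holds in the other variable.
If $N(1,1) = 1$, it follows that $N(a,b) \leq \max(a,b)$, and we take $p = \infty$.

Otherwise $N(1,1) = 2^{1/p}$ for some $1 \leq p < \infty$.
Let $\lambda_1 = 1$ and $\lambda_{k+1} = N(\lambda_k,1)$.
This sequence is nondecreasing.
Associativity gives $N(\lambda_j,\lambda_k) = \lambda_{j+k}$, and then homogeneity gives $\lambda_{jk} = \lambda_j\lambda_k$, by induction on $j$.
Whenever $2^s \leq k^r < 2^{s+1}$, we thus have $2^{s/p} \leq \lambda_k^r \leq 2^{(s+1)/p}$.
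Letting $r \to \infty$ yields $\lambda_k = k^{1/p}$.
So $N(j^{1/p},k^{1/p}) = (j+k)^{1/p}$ for all positive integers $j,k$, and the result follows by homogeneity and continuity.
\end{proof}

\section{Indivisible Spaces}\label{sec_ind}
Given Banach spaces $A_1,A_2,\dots$, we write $(\sum_k A_k)_p$ for their $\ell_p$-sum when $p < \infty$, and for their $c_0$-sum when $p = \infty$.

\subsection{Splitting}
Throughout this subsection, $E$ is separable and indivisible, and $p$ is the exponent from Proposition \ref{prop_lp}.
Formula \eqref{eq_gauge} splits a copy of $E$ into a finite-dimensional head and a tail.
The tail lies in a quotient of $E$ by a finite-dimensional subspace, and we now show that such quotients can be split again.

\begin{lem}\label{lem_split}
Let $F \subseteq F' \subseteq E$ be finite-dimensional subspaces, and let $\eps > 0$.
There are a finite-dimensional normed space $A$, a finite-dimensional subspace $H \subseteq E$, and an $\eps$-embedding
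$$U : E/F \to A \oplus_p E/H$$
whose second coordinate vanishes on $F'/F$.
\end{lem}
\begin{proof}
Choose $\delta > 0$ with $5\delta \leq \frac{\eps}{1+\eps}$, and a $\delta$-embedding $J_0 : E \to E$ satisfying \eqref{eq_gauge} with $\delta$ in place of $\eps$.
Let $u_1,\dots,u_r$ be a basis of $F'$, with biorthogonal functionals $u_1^*,\dots,u_r^* \in E^*$.
For $n$ large enough, there are $v_1,\dots,v_r \in E_n$ with $\sum_i \norm{u_i^*}\norm{v_i - J_0u_i} \leq \delta$.
Define
$$Jx = J_0x + \sum_{i=1}^r u_i^*(x)(v_i - J_0u_i).$$
Then $\norm{J - J_0} \leq \delta$ and $JF' \subseteq E_n$.

Let $V : E \to \ell_\infty^n \oplus_p E/E_n$ be given by
$$Vx = \bigl((\varphi_i(Jx))_{i \leq n},\ Jx + E_n\bigr),$$
so that $\norm{Vx} = N(R_n(Jx),T_n(Jx))$.
Replacing $J$ with $J_0$ changes this value by at most $2\delta\norm{x}$.
As \eqref{eq_gauge} holds at every time, including the one just chosen,
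$$\bigl|\norm{Vx} - \norm{x}\bigr| \leq 2\delta\norm{x} + \delta\norm{J_0x} + \bigl|\norm{J_0x} - \norm{x}\bigr| \leq 5\delta\norm{x}.$$
Thus $V$ is an $\eps$-embedding, and its second coordinate vanishes on $F'$.

In particular, $VF = B \oplus \{0\}$ for a subspace $B \subseteq \ell_\infty^n$.
Let $A = \ell_\infty^n/B$ and $H = E_n$.
Then $V$ induces a map $U : E/F \to A \oplus_p E/H$ with
$$\norm{U(x + F)} = \inf_{u \in F}\norm{V(x+u)},$$
so $U$ is an $\eps$-embedding too.
Its second coordinate vanishes on $F'/F$.
\end{proof}

Each application of this lemma uses a new copy of $E$, so the errors can be made summable.

\begin{prop}\label{prop_embed}
For every $\eps > 0$, there are finite-dimensional normed spaces $A_k$ and an $\eps$-embedding $E \to (\sum_k A_k)_p$.
\end{prop}
\begin{proof}
Choose $\eps_k > 0$ with $\prod_k (1+\eps_k) \leq 1+\eps$, and a dense sequence $(x_k : k \geq 1)$ in $E$.
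We recursively construct finite-dimensional subspaces $H_k \subseteq E$ and operators $Q_k : E \to E/H_k$, starting from $H_0 = \{0\}$ and the identity $Q_0$.

Given $Q_{k-1}$, choose a finite-dimensional $F' \supseteq H_{k-1}$ with $Q_{k-1}x_k \in F'/H_{k-1}$.
Lemma \ref{lem_split} gives an $\eps_k$-embedding
$$(U_k',U_k'') : E/H_{k-1} \to A_k \oplus_p E/H_k$$
with $A_k$ and $H_k$ finite-dimensional and $U_k''Q_{k-1}x_k = 0$.
Let $P_k = U_k'Q_{k-1}$ and $Q_k = U_k''Q_{k-1}$.
By induction, the map $x \mapsto (P_1x,\dots,P_kx,Q_kx)$ distorts norms by a factor of at most $\prod_{j \leq k}(1+\eps_j)$ in either direction, so it is an $\eps$-embedding
$$E \to A_1 \oplus_p \dots \oplus_p A_k \oplus_p E/H_k.$$

Let $Px = (P_kx : k \geq 1)$.
The upper estimates show that $\norm{(\norm{P_kx})_k}_p \leq (1+\eps)\norm{x}$ for all $x$.
As $Q_kx_k = 0$, we have $P_jx_k = 0$ for $j > k$.
So $Px_k$ is finitely supported, and $\norm{Px_k} \geq (1+\eps)^{-1}\norm{x_k}$.
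By density, $P$ takes values in $(\sum_k A_k)_p$, also when $p = \infty$, and it is an $\eps$-embedding.
\end{proof}

\subsection{Finite Exponents}
To exclude $p < \infty$, we need the solution of the distortion problem in a form that ignores signs.
For $u \in \ell_2$, let $|u|$ be the sequence of absolute values of its coordinates.

\begin{fact}[{\cite[Section 3]{os}; see also \cite{maurey}}]\label{fact_os}
There are sets $C, C' \subseteq S_{\ell_2}$, each at distance $0$ from the unit sphere of every infinite-dimensional subspace of $\ell_2$, such that $\langle |u|,|u'|\rangle \leq \frac{1}{2}$ for all $u \in C$ and $u' \in C'$.
\end{fact}

These can be taken to be two distinct, sufficiently late terms of the sequence of asymptotic sets constructed in \cite{os}.

\begin{lem}\label{lem_os}
Let $1 \leq p < \infty$, and let $E$ be isomorphic to a subspace of $Z = (\sum_k A_k)_p$, where each $A_k$ is finite-dimensional.
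Then $E$ has a coloring $f$ with $\osc(f,Y) \geq 1$ for every infinite-dimensional subspace $Y \subseteq E$.
\end{lem}
\begin{proof}
It suffices to color $Z$, since we can then compose with $\hat P$ for an isomorphic embedding $P : E \to Z$.
Define $m : S_Z \to S_{\ell_2}$ by $m(z) = (\norm{z_k}^{p/2})_k$.
This is the composition of a $1$-Lipschitz map into $S_{\ell_p}$ with the Mazur map, so it is uniformly continuous \cite[Theorem 9.1]{bl}.
Let
$$f(z) = \inf_{u \in C}\norm{m(z) - |u|}_2.$$

Fix an infinite-dimensional $Y \subseteq Z$ and $0 < \delta < 1$.
As the spaces $A_k$ are finite-dimensional, $Y$ contains unit vectors vanishing on any given finite set of coordinates.
We can therefore recursively choose $y_i \in S_Y$ and $b_i \in S_Z$, for $i \geq 1$, such that the $b_i$ have disjoint finite supports and $\norm{y_i - b_i} < 2^{-i}\delta$.
The vectors $m(b_i)$ are nonnegative, disjointly supported unit vectors of $\ell_2$.

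By Fact \ref{fact_os}, some unit vector $v = \sum_{i \leq r} c_i\, m(b_i)$ is within $\delta$ of some $u \in C$.
Let $b = \sum_{i \leq r}|c_i|^{2/p}b_i$.
Then $b \in S_Z$ and $m(b) = |v|$, so $f(b) \leq \delta$.
Moreover, $b$ is within $\delta$ of $\sum_{i \leq r}|c_i|^{2/p}y_i \in Y$, and hence within $2\delta$ of $S_Y$.

The same argument for $C'$ gives $b' \in S_Z$, within $2\delta$ of $S_Y$, such that $m(b')$ is within $\delta$ of $|u'|$ for some $u' \in C'$.
For every $u \in C$,
$$\bigl\lVert |u'| - |u| \bigr\rVert_2^2 = 2 - 2\langle |u|,|u'|\rangle \geq 1,$$
so $f(b') \geq 1-\delta$.
Since $f$ is uniformly continuous and $\delta$ was arbitrary, $\osc(f,Y) \geq 1$.
\end{proof}

The classification now follows.

\begin{thm}\label{thm_main}
A separable infinite-dimensional Banach space is indivisible if and only if it embeds almost isometrically into $c_0$.
\end{thm}
\begin{proof}
One direction is Proposition \ref{prop_c0}.
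For the other, let $E$ be indivisible, with exponent $p$.
If $p < \infty$, then Proposition \ref{prop_embed} and Lemma \ref{lem_os} give a coloring with oscillation at least $1$ on every isomorphic copy of $E$ in $E$, which is impossible.
So $p = \infty$.

By Proposition \ref{prop_embed}, for each $\eps > 0$ there is an $\eps$-embedding of $E$ into a $c_0$-sum of finite-dimensional spaces $A_k$.
Each $A_k$ has an $\eps$-embedding into some $\ell_\infty^{d_k}$, given by a fine enough finite net in its dual sphere.
Together these give an $\eps$-embedding of the sum into $c_0$.
As $\eps$ was arbitrary, $E$ embeds almost isometrically into $c_0$.
\end{proof}

\section{Isometry Groups}\label{sec_iso}
Let $G = \Iso(E)$ be the group of surjective linear isometries of $E$, with the strong operator topology.
Its left completion $\widehat G$ is its strong closure among all operators on $E$, and is a semigroup of linear isometric embeddings $E \to E$.

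\begin{defn}
The $G$-space $S_E$ \emph{has distortion} when there are a coloring $f$ and $\eps > 0$ such that $\osc(f,JE) \geq \eps$ for all $J \in \widehat G$.
The space $E$ is \emph{almost transitive} when $Gx$ is dense in $S_E$ for every $x \in S_E$.
\end{defn}

Hjorth's question, as stated in \cite{pestov}, asks whether the $G$-space $S_E$ has distortion for every separable $E$.
Its substance lies in the almost transitive case, which includes Hilbert space, the spaces $L_p[0,1]$ for $1 \leq p < \infty$, and the Gurarij space.
In that case, the definition above also gives distortion of each homogeneous space $G/G_x$ in the sense of \cite{kpt,pestov}.
Indeed, $g \mapsto f(gx)$ is left uniformly continuous, every right ideal of $\widehat G$ contains a set $JG$, and $JGx$ is dense in $S_{JE}$.
When $E$ is not almost transitive, our statement concerns the whole sphere, and we make no claim about individual orbits.

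We first check that almost transitivity is incompatible with the conclusion of Theorem \ref{thm_main}.
The device of moving a Euclidean section to pass near a given vector is also used in \cite{dr}.

\begin{fact}[{\cite{dvoretzky}}]\label{fact_dvoretzky}
For every $k$, the space $\ell_2^k$ embeds almost isometrically into every infinite-dimensional Banach space.
\end{fact}

\begin{lem}\label{lem_trans}
An infinite-dimensional almost transitive Banach space does not embed almost isometrically into $c_0$.
\end{lem}
\begin{proof}
Let $E$ be such a space, let $\delta = \frac{1}{20}$, and suppose that $P : E \to c_0$ is a $\delta$-embedding.
Fix $y \in S_E$, and choose $k$ such that $|(Py)_i| \leq \delta$ for all $i > k$.
Let $Z$ be the set of $z \in E$ with $(Pz)_i = 0$ for all $i \leq k$, a subspace of codimension at most $k$.
For $z \in S_Z$ we have $\norm{P(y+z)} \leq 1+2\delta$, so
$$\norm{y+z} \leq (1+\delta)(1+2\delta) < 1.2.$$

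By Fact \ref{fact_dvoretzky}, there is a $\delta$-embedding $V : \ell_2^{k+2} \to E$.
Choose $u$ with $\norm{Vu} = 1$.
After composing $V$ with an element of $G$, we may assume that $\norm{Vu - y} < \delta$.
Counting dimensions, we find $v$ orthogonal to $u$ with $Vv \in S_Z$.
Both $u$ and $v$ have norm at least $(1+\delta)^{-1}$, so
$$\norm{y + Vv} \geq \norm{V(u+v)} - \delta \geq \sqrt{2}\,(1+\delta)^{-2} - \delta > 1.2,$$
a contradiction.
\end{proof}

\begin{thm}\label{thm_hjorth}
Let $E$ be a nonzero separable Banach space, real or complex.
There is a Lipschitz function $f : S_E \to [0,1]$ that takes both values $0$ and $1$ on $J(S_E)$, for every $J \in \widehat G$.
In particular, the $G$-space $S_E$ has distortion.

If $E$ is infinite-dimensional and almost transitive, then $f$ can be chosen to work for all linear isometric embeddings $J : E \to E$.
\end{thm}
\begin{proof}
Regarding a complex space as a real one only enlarges $G$ and the set of isometric embeddings, so we may assume that $E$ is real.
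Let $\mathcal{J}$ be the semigroup of all linear isometric embeddings $E \to E$ if $E$ is infinite-dimensional and almost transitive, and let $\mathcal{J} = \widehat G$ otherwise.
We first find a Lipschitz coloring $h$ such that
$$\eta := \inf_{J \in \mathcal{J}}\osc(h,JE) > 0.$$

If $E$ is finite-dimensional, then every $J$ is surjective, and any nonconstant Lipschitz $h$ will do.
If $E$ is not almost transitive, choose $x_0 \in S_E$ whose orbit is not dense, and let $h(x) = \dist(x,Gx_0)$.
This function is nonconstant, continuous and $G$-invariant, so $h \circ J = h$ for all $J \in \widehat G$, and $\eta > 0$.
In the remaining case, $E$ is not indivisible, by Lemma \ref{lem_trans} and Theorem \ref{thm_main}.
So there are a coloring and an $\eps > 0$ such that the coloring has oscillation at least $\eps$ on the image of every $\eps$-embedding $E \to E$.
Let $h$ be a Lipschitz function within $\frac{\eps}{4}$ of this coloring.

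Now choose $J_0 \in \mathcal{J}$ with $\osc(h,J_0E) < \frac{5\eta}{4}$, and let $\alpha$ and $\beta$ be the infimum and supremum of $h \circ J_0$ on $S_E$.
Then $\eta \leq \beta - \alpha < \frac{5\eta}{4}$.
For any $J \in \mathcal{J}$, the values of $h \circ J_0$ on $J(S_E)$ lie in $[\alpha,\beta]$, and they form a set of diameter at least $\eta$, because $J_0J \in \mathcal{J}$.
They therefore include a value below $\alpha + \frac{\eta}{4}$ and a value above $\beta - \frac{\eta}{4}$.
Let $\theta : \R \to [0,1]$ be a Lipschitz function equal to $0$ below the first of these thresholds and to $1$ above the second.
Then $f = \theta \circ h \circ J_0$ is as required.
\end{proof}

\section{Nonexamples}\label{sec_non}
Theorem \ref{thm_main} shows that indivisibility is rare, and that it depends on the norm and not just on the isomorphism class.

\begin{cor}
The spaces $L_p[0,1]$ for $1 \leq p < \infty$, the space $C[0,1]$, and the Gurarij space are not indivisible.
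Neither is the space $c$ of convergent sequences, although it is isomorphic to $c_0$.
\end{cor}
\begin{proof}
The spaces in the first list contain $\ell_2$, so by Fact \ref{fact_james} they do not embed into $c_0$.
Suppose that $P : c \to c_0$ is a $\delta$-embedding, and let $\mathbf{1}$ be the constant sequence.
The unit vectors $e_n$ are weakly null in $c$, so $Pe_n \to 0$ coordinatewise, and $\limsup_n \norm{P(\mathbf{1} + e_n)} \leq 1+\delta$.
As $\norm{\mathbf{1} + e_n} = 2$, this forces $(1+\delta)^2 \geq 2$.
\end{proof}

For universal spaces, we do not need Fact \ref{fact_os}.
It is enough to record where the type of a vector crosses the diagonal, which after our reflection is one of the basic predicates of \cite{ab}.

\begin{prop}\label{prop_explicit}
Let $E$ be a separable infinite-dimensional Banach space, and for $x \in S_E$, let
$$f(x) = \min_{t \in [0,\infty]}\max(R_t(x),T_t(x)).$$
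Then $f$ is $1$-Lipschitz, and $\osc(f,Y) \geq \frac{1}{2}$ for every subspace $Y \subseteq E$ containing isomorphic copies of both $c_0$ and $\ell_1$.
\end{prop}
\begin{proof}
The function $f$ is a minimum of $1$-Lipschitz functions.
As heads increase and tails decrease, for every $n$ and every $x \in S_E$,
$$\min(R_n(x),T_n(x)) \leq f(x) \leq \max(R_n(x),T_n(x)).$$

Fix $0 < \delta < 1$, and let $X$ be either $c_0$ or $\ell_1$.
By Fact \ref{fact_james}, there is a $\delta$-embedding $V : X \to Y$.
Let $y = \hat Ve_1$, and choose a time $n$ at which $y$ is $\delta$-settled.
By Fact \ref{fact_kkm}, there is a unit vector $z$ in the closed span of $Ve_2,Ve_3,\dots$ with $R_n(z) = 0$ and $T_n(z) = 1$.
Then $R_n(y+z)$ and $T_n(y+z)$ both lie in $[1-\delta,1+\delta]$.
Let $x = (y+z)/\norm{y+z}$.

The vectors $V^{-1}y$ and $V^{-1}z$ have disjoint supports.
If $X = \ell_1$, then $\norm{y+z} \geq 2(1+\delta)^{-2}$, so $f(x) \leq \frac{1}{2}(1+\delta)^3$.
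If $X = c_0$, then $\norm{y+z} \leq (1+\delta)^2$, so $f(x) \geq (1-\delta)(1+\delta)^{-2}$.
Letting $\delta \to 0$ completes the proof.
\end{proof}

The space $C[0,1]$ and the Gurarij space each contain every separable Banach space.
On either of them, this single coloring thus has oscillation at least $\frac{1}{2}$ on every subspace isomorphic to the whole space, whatever the constant of isomorphism.

\end{document}
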